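\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Suc}{\mathcal{S}}
\newcommand{\ap}{\alpha_{\Phi}}
\newcommand{\bp}{\beta_{\Phi}}
\newcommand{\dep}{\delta_{\Phi}}
\newcommand{\kp}{\kappa_{\Phi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}

\begin{document}

\title[The strong quantitative Wulff inequality in sharp form]{The strong quantitative Wulff inequality with sharp exponent and optimal dimensional growth}
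\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every surface tension on $\Rn$, the deficit in the Wulff inequality is shown to control the square of the oscillation index of a set of finite perimeter. If the Wulff shape has its barycenter at the origin, the squares of the Fraenkel asymmetry and of the oscillation index add up to at most $Cn^2$ times the deficit, with $C$ universal. The exponents and the order $n^2$ are optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability in the Wulff inequality}
Fix $n\geq2$ and write $n'=n/(n-1)$. A \emph{surface tension} is the support function $f$ of a bounded open convex set $K\subset\Rn$ containing the origin. The set $K$ is called the \emph{Wulff shape}, and its gauge function is denoted by $f_*$, so that $K=\{f_*<1\}$. To a set of finite perimeter $E$ with $0<|E|<\infty$ one associates its \emph{surface energy} and its \emph{deficit},
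\[
\Phi(E)=\int_{\pa^*E}f(\nu_E)\,d\Hn,\qquad \dep(E)=\frac{\Phi(E)}{n|K|^{1/n}|E|^{1/n'}}-1 .
\]
The Wulff inequality says that $\dep(E)\geq0$, and that the deficit vanishes only when $E$ is homothetic to $K$; see \cite{Maggi}.

There are two standard measures of how far $E$ is from being homothetic to $K$. The \emph{asymmetry index}
\[
\ap(E)=\min_{y\in\Rn}\Big\{\frac{|E\Delta(y+rK)|}{|E|}:\ |rK|=|E|\Big\}
\]
compares the two sets in measure. The \emph{oscillation index}
\[
\bp(E)=\min_{y\in\Rn}\bigg(\frac{1}{n|K|^{1/n}|E|^{1/n'}}\int_{\pa^*E}f(\nu_E(x))-\nu_E(x)\cdot\frac{x-y}{f_*(x-y)}\,d\Hn(x)\bigg)^{1/2}
\]
also compares their normals.

Sharp stability in terms of the asymmetry is due to Fusco, Maggi, and Pratelli \cite{FuMP} for the perimeter and to Figalli, Maggi, and Pratelli \cite{FiMP} in general:
\begin{equation}\label{FMP}
\ap(E)^2\leq C(n)\,\dep(E).
\end{equation}
The constant in \cite{FiMP} is of order $n^{17}$. For convex sets $E$ it was lowered to order $n^7$ by Segal \cite{Segal}, to $n^6$ by Harutyunyan \cite{Har}, and to $n^{11/2}$ by Kolesnikov and Milman \cite{KM}, whose bound goes through the Kannan--Lov\'asz--Simonovits constant. Harutyunyan conjectured that the correct order is $n^2$. The logarithmic Brunn--Minkowski inequality, recently proved for symmetric bodies in \cite{OAI} and for centered bodies by Liu, Sun, and Xiong \cite{LSX}, gives strong lower bounds for the deficit of a convex set in terms of support functions. It does not apply to nonconvex sets.

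For the perimeter, Fusco and Julin \cite{FJ} showed that $\bp(E)^2$ may be added to the left side of \eqref{FMP}. Neumayer \cite{Neu} introduced the anisotropic index $\bp$ and proved that
\begin{equation}\label{Neu}
\ap(E)^2+\bp(E)^{4n/(n+1)}\leq C\,\dep(E)
\end{equation}
for arbitrary $f$. She conjectured that $4n/(n+1)$ can be replaced by $2$, and proved this for uniformly elliptic $f$ and for crystalline $f$ in the plane. DeMason \cite{DeM} treated crystalline $f$ in every dimension; see also \cite{FZ}. In these results the constant depends on the ellipticity of $f$ or on the polytope $K$, so the general case does not follow by approximation.

\subsection{Statements of the main results}
We prove the exponent $2$ for every surface tension, and the order $n^2$ for every set of finite perimeter. Throughout the paper, $C$ and $c$ denote positive \emph{universal} constants, independent of $n$, $f$, and $E$.

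\begin{theorem}\label{main}
For every surface tension $f$ and every set of finite perimeter $E\subset\Rn$ with $0<|E|<\infty$,
\begin{equation}\label{mainalpha}
\ap(E)^2\leq Cn^2\,\dep(E).
\end{equation}
If the barycenter of $K$ is the origin, in particular if $f$ is even, then
\begin{equation}\label{mainboth}
\ap(E)^2+\bp(E)^2\leq Cn^2\,\dep(E).
\end{equation}
\end{theorem}

Neither the exponents nor the factor $n^2$ can be improved; see Example~\ref{boxes}.

A translation of $K$ adds a linear function to $f$. This leaves $\Phi$, $\dep$, and $\ap$ unchanged, so every surface energy is represented by a surface tension to which \eqref{mainboth} applies. The index $\bp$, however, does depend on the position of the origin in $K$. We measure this position by
\[
\kp=\sup_{\nu\in S^{n-1}}\frac{f(-\nu)}{f(\nu)} .
\]
Thus $\kp=1$ when $f$ is even, and it is classical that $\kp\leq n$ when $\bary K=0$. The next theorem covers all surface tensions, and it improves the constant for $\bp$ alone.

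\begin{theorem}\label{osc}
For every surface tension $f$ and every set of finite perimeter $E\subset\Rn$ with $0<|E|<\infty$,
\begin{equation}\label{oscgeneral}
\bp(E)^2\leq C\kp^2\,n^2\,\dep(E).
\end{equation}
If the barycenter of $K$ is the origin, then
\begin{equation}\label{osccentered}
\bp(E)^2\leq Cn(\kp+\log n)\,\dep(E).
\end{equation}
\end{theorem}

For even $f$, the best constant for $\bp^2$ alone therefore lies between $cn$ and $Cn\log n$, the lower bound coming again from Example~\ref{boxes}. We do not know whether the factor $\kp+\log n$ can be removed from \eqref{osccentered}.

Some dependence on the position of the origin is unavoidable in \eqref{oscgeneral}. Example~\ref{pyramid} shows that, for $n\geq3$, the constant grows at least linearly in $\kp$, and that no inequality $\bp^{\,p}\leq C(n)\dep$ with $p<4$ holds for all $f$. This bears on \eqref{Neu}, whose constant is stated in \cite{Neu} to depend on $n$ alone. The reduction by John's lemma used there includes a translation of $K$, so that statement should be read with $K$ suitably centered.

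\subsection{Outline of the proofs}
The proofs in \cite{FJ,Neu,DeM} use a selection principle, and they obtain the exponent $2$ from the regularity or rigidity of almost-minimizers. Neither is available for a general surface tension, and we argue differently.

We run Eldan's stochastic localization \cite{Eldan} on the uniform measures on $K$ and on $E$ at the same time, with one Brownian motion and in coordinates determined by $K$. Coupled localizations were used by Eldan to study the stability of the Brunn--Minkowski inequality for convex sets, and a related coupling was used by Eldan and Mikulincer \cite{EM} for the Shannon--Stam inequality. We show that a weighted version of the Wulff deficit decreases on average along the process, and that the decrease pays for the relative motion of the two barycenters. Since $E$ is not convex, a small amount of distant mass can spoil its barycenter. We discard such mass as it appears and charge it to the deficit, in the spirit of the removal of a critical subset in \cite{FiMP}. The outcome is that, outside an event of probability $Cn\dep(E)$, a random point of $E$ is a random point of $K$ moved by a superposition of translations, one for each scale, of total energy at most $Cn\dep(E)$.

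It remains to know how much a single translation $z$ moves the boundary of a convex body. If $K$ has volume one, barycenter zero, and covariance matrix $A$, then
\begin{equation}\label{introJ}
\int_{\pa K}\frac{(z\cdot\nu_K)^2}{f(\nu_K)}\,d\Hn\leq A^{-1}z\cdot z .
\end{equation}
This gains a factor $n$ over the pointwise bound on the integrand. We deduce it from the tensor inequality at the heart of \cite{OAI}; it is an infinitesimal relative of the centered inequality of \cite{LSX}. The other recent input is Letwin's variance bound for quadratic forms \cite{Letwin}, which controls the change of coordinates along the process.

Section~\ref{prelim} collects preliminary facts. Section~\ref{translations} proves \eqref{introJ} and its consequences, and Section~\ref{localization} constructs the process. Theorems~\ref{main} and~\ref{osc} are proved in Section~\ref{stability}, and Section~\ref{examples} contains the two examples.

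\section{Preliminaries}\label{prelim}

We write $f_L$ for the support function of a convex set $L$. For a matrix $M$, we write $M[v,v']=Mv\cdot v'$, and $|M|$ and $\|M\|$ are the Hilbert--Schmidt and operator norms. We omit $d\Hn$ from boundary integrals, in which $\nu$ always denotes the outer unit normal.

\subsection{The deficit and the oscillation index}\label{reduction}
By scaling we may assume that $|E|=|K|=1$, and we then set
\[
D=n\,\dep(E)=\Phi(E)-n .
\]
Since $\operatorname{div}(x/f_*)=(n-1)/f_*$, the divergence theorem gives, as in \cite[Section 2.3]{Neu},
\begin{equation}\label{betaformula}
\bp(E)^2=\dep(E)+\frac{n-1}{n}\min_{y\in\Rn}\int_{(E-y)\Delta K}\Big|1-\frac1{f_*}\Big|\,dx .
\end{equation}
Comparing a measurable set $Z$ with the dilate of $K$ of the same volume, we also have
\begin{equation}\label{bathtub}
\int_Z\frac{dx}{f_*}\leq n'|Z|^{1/n'} .
\end{equation}
Hence $\ap$, $\bp$, and $\dep$ all pass to the limit in the usual approximation of a set of finite perimeter by smooth sets \cite{Maggi}. Until the end of Section~\ref{stability}, we therefore assume that $E$ is bounded, open, and smooth, that $|E|=|K|=1$, and that $D>0$.

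The next lemma concerns the part of $K$ that $E$ misses. We write $\Phi(E;rK)=\int_{\pa E\cap rK}f(\nu)$ and
\[
m(r)=|rK\setminus E|,\qquad\text{so that}\qquad\int_{K\setminus E}(1-f_*)\,dx=\int_0^1m(r)\,dr .
\]

\begin{lemma}\label{missing}
For almost every $r\in(0,1)$,
\begin{align}
\Phi(E;rK)+\frac{n-1}{2}\,m(r)&\leq D+m'(r),\label{union}\\
\Big(1-\frac{m(r)}{r^n}\Big)m(r)&\leq\int_{\pa E\cap rK}\big(rf(\nu)-x\cdot\nu\big).\label{intersection}
\end{align}
Moreover,
\begin{equation}\label{singular}
\int_{K\setminus E}\Big(\frac1{f_*}-1\Big)dx\leq D+C\Big(1+\frac{\kp}{n}\Big)\int_{K\setminus E}(1-f_*)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For almost every $r$, the set $\pa E\cap\pa(rK)$ is $\Hn$-null and $m'(r)=\int_{\pa(rK)\setminus E}f(\nu)$. The Wulff inequality for $E\cup rK$ then reads
\[
n+D-\Phi(E;rK)+m'(r)\geq n(1+m(r))^{1/n'},
\]
which gives \eqref{union} because $m(r)\leq1$.

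Next let $F=E\cap rK$ and $s=|F|/r^n=1-m(r)/r^n$; we may assume $s>0$. As $rf(\nu)-x\cdot\nu$ vanishes on $\pa(rK)$, the right side of \eqref{intersection} equals
\[
r\Phi(F)-n|F|\geq n|F|(s^{-1/n}-1)\geq|F|(1-s)=s\,m(r).
\]

Finally, choose $r\in(1/2,3/4)$ as above with $m'(r)\leq4m(3/4)\leq16\int_0^1m$. Apply the Wulff inequality for the surface tension $\nu\mapsto f(-\nu)$ to $Z=rK\setminus E$. Together with \eqref{bathtub} and \eqref{union}, it gives
\[
(n-1)\int_Z\frac{dx}{f_*}\leq n|Z|^{1/n'}\leq\Phi(E;rK)+\kp m'(r)\leq D+(1+\kp)m'(r).
\]
On $K\setminus rK$ we have $1/f_*-1\leq2(1-f_*)$, and \eqref{singular} follows.
\end{proof}

\subsection{Log-concave measures}
A real log-concave random variable $\xi$ with mean $0$ and variance $1$ has density at most $1$ and satisfies
\begin{equation}\label{oneD}
\PR(\xi\geq0)\geq1/e,\qquad\EE e^{c|\xi|}\leq2,\qquad\operatorname{ess\,sup}\xi\geq1 .
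\end{equation}
See \cite{BGVV,LV}. The last property is the classical bound $\EE\zeta^2\leq2(\EE\zeta)^2$ for nonnegative log-concave $\zeta$.

We call a probability measure $\mu=q\,1_K\,dy$ \emph{admissible on $K$} if $q=e^{-V}$ with $V$ a convex polynomial of degree at most two. We denote its barycenter by $b$ and its covariance matrix by $A$, and we set
\[
|z|_\mu=|A^{-1/2}z|,\qquad h(\nu)=f(\nu)-b\cdot\nu .
\]
By \eqref{oneD} and by the Brascamp--Lieb inequality, respectively,
\begin{equation}\label{dikin}
|A^{1/2}\nu|\leq h(\nu),\qquad A^{-1}\geq\nabla^2V .
\end{equation}
Integrating $V(y)-V(y_0)\leq\nabla V(y)\cdot(y-y_0)$ by parts, with $y_0\in K$, gives
\begin{equation}\label{meanV}
V(b)\leq\int V\,d\mu\leq\inf_KV+n .
\end{equation}
By the convexity of $V$, it follows that for measurable $L\subset K$ and $0<r\leq1$,
\begin{equation}\label{dilation}
\mu\big(b+r(L-b)\big)\geq r^ne^{-n(1-r)}\mu(L).
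\end{equation}

Letwin \cite[Theorem 1.2]{Letwin} proved that $\Var(M[\xi,\xi])\leq8|M|^2$ for every symmetric matrix $M$ and every log-concave random vector $\xi$ in $\Rn$ with mean zero and identity covariance. By duality, the matrices $H_k=\EE[\xi_k\,\xi\otimes\xi]$ satisfy
\begin{equation}\label{third}
\sum_{k=1}^n|H_k\zeta|^2=\big|\EE[(\zeta\cdot\xi)\,\xi\otimes\xi]\big|^2\leq8|\zeta|^2\qquad\text{for all }\zeta\in\Rn .
\end{equation}
Any universal constant in place of $8$ would serve, so one may also use the Kannan--Lov\'asz--Simonovits inequality proved in \cite{BKL}.

For probability densities we write $\Ent(\rho)=-\int\rho\log\rho$ and $\Ent(\rho'|\rho)=\int\rho'\log(\rho'/\rho)$. We use the entropy inequality $\int g\,d\rho'\leq\Ent(\rho'|\rho)+\log\int e^g\,d\rho$, and we write $\Ent_2(s)=-s\log s-(1-s)\log(1-s)$.

\subsection{Moment coordinates}
The two lemmas in this subsection are due, for even measures, to \cite[Sections 3--6]{OAI}. We need them for centered measures, so we include proofs. Let $\mu=e^{-V}dx$ be a probability measure on $\Rn$ with barycenter zero, where $V$ is smooth and $\nabla^2V\geq\e\,\Id$ for some $\e>0$.

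\begin{lemma}\label{moment}
There is a smooth function $\varphi$ with $0<\nabla^2\varphi\leq(4/\e)\Id$ such that $\nabla\varphi$ is a diffeomorphism of $\Rn$ that pushes $e^{-\varphi}dy$ forward to $\mu$.
\end{lemma}

\begin{proof}
Let $\mu_R$ be the normalized restriction of $\mu$ to the ball of radius $R$, translated to have barycenter zero. By \cite[Theorem 1.1]{BB}, there is a smooth convex $\varphi_R$ whose gradient is a diffeomorphism onto the translated ball and pushes $e^{-\varphi_R}dy$ to $\mu_R$. By \cite[Proposition 3.1 and Remark 3.5]{Klartag}, $\nabla^2\varphi_R\leq(4/\e)\Id$. Translate $\varphi_R$ so that its minimum is at $0$. If $x=\nabla\varphi_R(y')$, then $\varphi_R(y)-\varphi_R(0)\geq(x\cdot y)_+-x\cdot y'$. Integrating against $e^{-\varphi_R(y')}dy'$ gives
\[
\gamma|y|-n\leq\varphi_R(y)-\varphi_R(0)\leq2|y|^2/\e
\]
for large $R$, with $\gamma>0$ independent of $R$. In particular $\varphi_R(0)$ is bounded. The Monge--Amp\`ere equations for the $\varphi_R$ are then locally uniformly elliptic with locally uniformly Lipschitz right sides. By the Evans--Krylov and Schauder estimates, a subsequence converges locally smoothly to a function $\varphi$ with the stated Hessian bounds. By dominated convergence, $\nabla\varphi$ pushes $e^{-\varphi}dy$ to $\mu$. This gradient is injective and has dense image, so it is onto by convexity.
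\end{proof}

Set $\tau=\nabla^2\varphi\circ(\nabla\varphi)^{-1}$ and $\pa_i^*=\pa_iV-\pa_i$. Summing over repeated indices, we write $\pa^*W=\pa_i^*W_i$ for a vector field and $(\pa^*M)_j=\pa_i^*M_{ij}$ for a matrix field. A change of variables gives $\pa^*\tau=x$, as observed in \cite{Fathi}. The tensor $\tau_{il}\pa_l\tau_{jk}$ is the third derivative of $\varphi$, so it is symmetric in $i,j,k$. Let
\[
\LL u=\pa^*(\tau\nabla u)=x\cdot\nabla u-\tr(\tau\nabla^2u).
\]

\begin{lemma}\label{tensor}
For $u\in C_c^\infty(\Rn)$, let $S=\tau\,\nabla^2u\,\tau$ and $W=\pa^*S$. Then
\begin{equation}\label{tensorineq}
\int\nabla^2V[W,W]+\tr(\nabla^2V\,S\tau^{-1}S)\,d\mu\leq\int(\pa^*W)^2\,d\mu .
\end{equation}
The functions $\pa^*W$ obtained in this way are dense in the orthogonal complement of the affine functions in $L^2(\mu)$.
\end{lemma}

\begin{proof}
The two properties of $\tau$ give $W=\tau\nabla(\LL u-u)$. Hence $\pa^*W=\LL(\LL-1)u$, and $(\nabla W)\tau$ is symmetric, where $(\nabla W)_{jk}=\pa_kW_j$. Put $M=\tau\nabla^2u$ and $\mathcal R=\int\tr(\nabla^2V\,S\tau^{-1}S)\,d\mu$. For vector fields $X,Y$, one of which has compact support, integration by parts gives
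\begin{equation}\label{bochner}
\int\pa^*X\,\pa^*Y\,d\mu=\int\pa_kX_i\,\pa_iY_k+\nabla^2V[X,Y]\,d\mu .
\end{equation}
Applying this to the columns of $S$ and $M$, and then to those of $\tau$ and $M^2$, we find
\begin{align*}
\int\tr(\nabla W\,M)\,d\mu&=\mathcal R+\int I_1\,d\mu,& I_1&=\pa_kS_{ij}\,\pa_iM_{kj},\\
\int\tr(M^2)\,d\mu&=\mathcal R+\int I_2\,d\mu,& I_2&=\pa_k\tau_{ij}\,\pa_i(M^2)_{kj}.
\end{align*}
Both $I_1$ and $I_2$ are invariant under linear changes of coordinates, so we evaluate them at a point where $\tau=\Id$. There $\pa_i\tau_{jk}$ is symmetric. With $U_{ikj}=\pa_{ikj}u$, $P_{ikj}=\pa_i\tau_{kl}\,\pa_{lj}u$, and $P'_{ikj}=P_{kji}$,
\[
I_1=|U|^2+3\langle U,P\rangle+|P|^2+\langle P,P'\rangle,\qquad I_2=2\langle U,P\rangle+|P|^2+\langle P,P'\rangle .
\]
Thus $2I_1-I_2=\frac12|2U+P+P'|^2\geq0$. Since $(\nabla W-M)\tau$ is symmetric, $\nabla W-M$ has real eigenvalues, and so
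\[
\int\tr\big((\nabla W)^2\big)\,d\mu\geq\int2\tr(\nabla W\,M)-\tr(M^2)\,d\mu\geq\mathcal R .
\]
Now \eqref{tensorineq} follows from \eqref{bochner} with $X=Y=W$.

The operator $\LL$ is the weighted Laplacian of the metric $\tau^{-1}$ with measure $\mu$. This metric is complete because $\tau$ is bounded. By Chernoff's theorem \cite{Chernoff}, all powers of $\LL$ are essentially self-adjoint on $C_c^\infty$, and hence so is $\LL(\LL-1)$. (A direct cutoff argument is given in \cite[Section 5]{OAI}.) If $g\in L^2(\mu)$ is orthogonal to every $\pa^*W$, there are therefore $u_j\in C_c^\infty$ with $u_j\to g$ and $\LL(\LL-1)u_j\to0$ in $L^2(\mu)$. Two integrations by parts give
\[
\int|\tau^{1/2}\nabla^2u_j\,\tau^{1/2}|^2\,d\mu=\int u_j\,\LL(\LL-1)u_j\,d\mu\to0,
\]
so $g$ is affine. Conversely, each $\pa^*\pa^*S$ is orthogonal to the affine functions.
\end{proof}

\section{Translations of the Wulff shape}\label{translations}

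We begin with the weighted form of \eqref{introJ}.

\begin{proposition}\label{J}
Let $\mu=q\,1_L\,dy$ be admissible on a bounded open convex set $L$, with barycenter $b$. Then for every $z\in\Rn$,
\[
\int_{\pa L}\frac{(z\cdot\nu)^2}{(y-b)\cdot\nu}\,q\leq|z|_\mu^2 .
\]
\end{proposition}

\begin{proof}
Both sides are continuous under Hausdorff convergence of $L$. We may therefore assume that $b=0$ and that $L$ is a polytope $\{a_i\cdot x<1\text{ for all }i\}$ with distinct facets $F_i\subset\{a_i\cdot x=1\}$. For large $k$, let $\chi_i=e^{k(a_i\cdot x-1)}$, and let $\mu_k=e^{-V_k}dx$ be the probability measure on $\Rn$ with
\[
V_k=-\log q+\frac{|x|^2}{k}+\sum_i\chi_i+\text{constant}.
\]
Denote its barycenter and covariance by $b_k$ and $A_k$. We apply Lemma~\ref{tensor} to $\mu_k$, with the origin moved to $b_k$. In this proof, integrals without a specified measure are taken against $\mu_k$.

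The function $g=z\cdot\nabla V_k-A_k^{-1}[z,x-b_k]$ is orthogonal to the affine functions, and
\[
\int g^2=\int\nabla^2V_k[z,z]-A_k^{-1}[z,z].
\]
For $S,W$ as in Lemma~\ref{tensor} we have $\int g\,\pa^*W=\int\nabla^2V_k[W,z]$. Thus \eqref{tensorineq} can be rewritten as
\[
\int\nabla^2V_k[W-z,W-z]+\tr(\nabla^2V_k\,S\tau^{-1}S)\leq A_k^{-1}[z,z]+\int(\pa^*W-g)^2 .
\]
Since $\nabla^2V_k\geq k^2\sum_i\chi_i\,a_i\otimes a_i$, the left side is at least $\sum_i(N_i+R_i)$, where
\[
N_i=k^2\int\chi_i\,(a_i\cdot(W-z))^2,\qquad R_i=k^2\int\chi_i\,\frac{S[a_i,a_i]^2}{\tau[a_i,a_i]} .
\]
The identities $W=\pa^*S$ and $x-b_k=\pa^*\tau$ give
\[
k\int\chi_i\,a_i\cdot W=k^2\int\chi_i\,S[a_i,a_i],\qquad k\int\chi_i\,a_i\cdot(x-b_k)=k^2\int\chi_i\,\tau[a_i,a_i].
\]
Writing $z=W+(z-W)$ and using the Cauchy--Schwarz inequality, we obtain
\[
|a_i\cdot z|\,k\int\chi_i\leq R_i^{1/2}\Big(k\int\chi_i\,a_i\cdot(x-b_k)\Big)^{1/2}+N_i^{1/2}\Big(\int\chi_i\Big)^{1/2}.
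\]
We apply Cauchy--Schwarz once more, sum over $i$, and let $\pa^*W\to g$. This gives
\[
\sum_i\frac{(a_i\cdot z)^2\big(k\int\chi_i\big)^2}{k\int\chi_i\,\big(a_i\cdot(x-b_k)+1/k\big)}\leq A_k^{-1}[z,z].
\]
Now let $k\to\infty$. Then $b_k\to0$ and $A_k\to A$. Since $\int_{\mathbb R}ke^{ks}\exp(-e^{ks})\,ds=1$, the measures $k\chi_i\,\mu_k$ converge, together with their masses and first moments, to $|a_i|^{-1}q\,\Hn$ restricted to $F_i$. On $F_i$ we have $\nu=a_i/|a_i|$ and $y\cdot\nu=1/|a_i|$, and the proposition follows.
\end{proof}

For $\mu$ admissible on $K$, define
\begin{equation}\label{QG}
Q_z(y)=\sup_{\nu\neq0}\frac{(z\cdot\nu)^2}{h(\nu)\,(f(\nu)-y\cdot\nu)}\quad(y\in K),\qquad G(y)=\sup_{\nu\neq0}\frac{(y\cdot\nu-f(\nu))_+}{h(\nu)}\quad(y\in\Rn).
\end{equation}
The function $G$ measures how far a point lies outside $K$, in the gauge centered at $b$. The sublevel sets of $Q_z$ are convex. Since $s-\ell\leq s^2/4\ell$ for $\ell>0$, we have
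\begin{equation}\label{GQ}
G(y+z)\leq Q_z(y)/4\qquad\text{for }y\in K .
\end{equation}

\begin{lemma}\label{shift}
Let $\mu$ be admissible on $K$. For all $z\in\Rn$ and $s>0$,
\begin{equation}\label{shiftbounds}
\mu(Q_z>s)\leq\frac{C|z|_\mu^2}{s},\qquad\int G(y+z)\,d\mu(y)\leq C\log n\;|z|_\mu^2 .
\end{equation}
\end{lemma}

\begin{proof}
The statement is affine invariant, so we assume that $b=0$, $A=\Id$, and $z\neq0$. Then $h=f\geq1$ on $S^{n-1}$ and $G=(f_*-1)_+$.

\medskip
\noindent\emph{Step 1: Convex subsets.} Let $L\subset K$ be convex with $\mu(L)\geq1/2$. The normalized restriction of $\mu$ to $L$ is at most $2\mu$. Its barycenter $b'$ therefore satisfies $|b'|\leq\sqrt2$. Its one-dimensional marginals have density at most $2$, so its covariance is at least $\Id/48$. On $\pa L$ we have $(y-b')\cdot\nu\leq3f(\nu)$, and Proposition~\ref{J} gives
\begin{equation}\label{robustJ}
\int_{\pa L}\frac{(z\cdot\nu)^2}{f(\nu)}\,q\leq C|z|^2 .
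\end{equation}

\noindent\emph{Step 2: The first estimate.} The function $\Theta=1/Q_z$ is positive and concave on $K$. At a point of differentiability, $\nabla\Theta=-f(\nu)\nu/(z\cdot\nu)^2$, where $\nu$ is a unit vector attaining the supremum in \eqref{QG}. By the coarea formula and \eqref{robustJ} for the sets $\{\Theta>r\}$,
\[
\mu(\Theta\leq t)=\int_0^t\int_{\{\Theta=r\}}\frac{(z\cdot\nu)^2}{f(\nu)}\,q\;dr\leq Ct|z|^2
\]
as long as the left side is at most $1/2$. The left side is continuous in $t$, so the bound holds for all $t$ after doubling $C$.

\medskip
\noindent\emph{Step 3: The second estimate.} Write $G_z(y)=G(y+z)$. On $K$ we have $G_z\leq|z|$, so we may assume that $|z|\leq1$. By \eqref{GQ} and Step 2, $\mu(G_z>s)\leq C|z|^2/s$, whence
\[
\int_{\{G_z>1/n\}}G_z\,d\mu\leq C\log n\;|z|^2 .
\]
It remains to bound the integral over $\{G_z\leq1/n\}$ by $C|z|^2$. For this we may assume that $|z|^2\leq c/n$ with $c$ small. We need two observations.

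First, $L=K\cap(K-z)$ has $\mu(L)\geq1/2$. Indeed, the set $L'=\{Q_z\leq1/(20n)\}$ has measure at least $9/10$ by Step 2. For $r=1-1/(20n)$, inequality \eqref{GQ} applied to $z/r$ shows that $rL'\subset L$, and \eqref{dilation} gives $\mu(rL')\geq1/2$.

Second, $q(-z)\geq e^{-Cn}\sup_Kq$. Indeed, $V\geq V(-z)$ on a half-space with $-z$ on its boundary. This half-space has measure at least $1/e-|z|\geq1/4$, so \eqref{meanV} gives $V(-z)\leq\inf_KV+4n$.

Now let $y\in K$ with $t=G_z(y)\in(0,1/n]$, and write $y+z=(1+t)y_0$ with $y_0\in\pa K$. If $\nu$ is an outer normal to $K$ at $y_0$, then $t\leq z\cdot\nu/f(\nu)$. Moreover,
\[
y_0-z=\frac{1}{1+t}\,y+\frac{t}{1+t}\,(-z)\in K .
\]
So $y_0-z\in\pa L$, and log-concavity and the second observation give $q(y)\leq Cq(y_0-z)$. In the coordinates $(t,y_0)$ the volume element is $(1+t)^{n-1}f(\nu)\,dt\,d\Hn(y_0)$. Therefore
\[
\int_{\{G_z\leq1/n\}}G_z\,d\mu\leq C\int_{\pa L}\frac{(z\cdot\nu)^2}{f(\nu)}\,q\leq C|z|^2,
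\]
by \eqref{robustJ} and the first observation.
\end{proof}

\section{Localization of the deficit}\label{localization}

In this section we assume that $\bary K=0$.

\subsection{The deficit of a pair of measures}
Let $\mu$ be admissible on $K$, and let $\rho=p\,1_E\,dx$ be a probability measure with $p$ smooth and positive on $\overline E$. We define
\begin{equation}\label{pairdeficit}
\Delta(\rho,\mu)=\int_{\pa E}f(\nu)\,p+\max_\pi\int-y\cdot\nabla\log p(x)\,d\pi(x,y)-n+\Ent(\rho)-\Ent(\mu),
\end{equation}
where $\pi$ ranges over the couplings of $\rho$ and $\mu$. For the uniform measures, $\Delta(\rho,\mu)=D$.

\begin{lemma}\label{pair}
The number $\Delta=\Delta(\rho,\mu)$ is nonnegative. For $z\in\Rn$ and $\Lambda\geq\sqrt{2n}$,
\begin{align}
\int_{\pa E}h(\nu)\,p&\leq Cn(1+\Delta),\label{pair1}\\
\int_{\pa E}\frac{(z\cdot\nu)^2}{h(\nu)}\,p&\leq C|z|_\mu^2\,(1+\Delta),\label{pair2}\\
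\int_{\pa E}\big(h(\nu)-\Lambda|A^{1/2}\nu|\big)_+\,p&\leq2\Delta+2\Ent_2(n/\Lambda^2).\label{pair3}
\end{align}
\end{lemma}

\begin{proof}
We use the transport proof of the Wulff inequality, as in \cite{FiMP}. Let $\mu'$ be a probability measure with bounded density, concentrated on a convex set $L\subset K$. Let $\nabla\psi$ be the Brenier map from $\rho$ to $\mu'$, with $\psi$ convex on $\Rn$ and $\nabla\psi\in\overline L$. Its pointwise Hessian satisfies $\tr\nabla^2\psi\geq n+\log\det\nabla^2\psi$ and the Monge--Amp\`ere equation $\rho$-almost everywhere \cite{McCann}. The singular part of the distributional Laplacian is nonnegative. Mollifying $\psi$ and integrating by parts, we get
\[
\int_{\pa E}f_L(\nu)\,p-\int\nabla\psi\cdot\nabla\log p\,d\rho\geq n+\Ent(\mu')-\Ent(\rho).
\]
The choice $\mu'=\mu$, $L=K$ shows that $\Delta\geq0$.

Now let $L\subset K$ be convex with $s=\mu(L)>0$. Apply the last inequality to the normalized restriction of $\mu$ to $L$, and also, with $K$ in place of $L$, to its normalized restriction to $K\setminus L$. Mixing the two transport plans with weights $s$ and $1-s$ produces a coupling of $\rho$ and $\mu$. The same mixture of the two entropies equals $\Ent(\mu)-\Ent_2(s)$. Hence
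\begin{equation}\label{mixture}
s\int_{\pa E}(f-f_L)(\nu)\,p\leq\Delta+\Ent_2(s).
\end{equation}
For \eqref{pair1}, take $L=b+(1-1/n)(K-b)$. Then $f-f_L=h/n$, and $s\geq1/(4e)$ by \eqref{dilation}. For \eqref{pair2}, take $L=\{Q_z\leq C|z|_\mu^2\}$ with $C$ so large that $s\geq1/2$ by Lemma~\ref{shift}. Then $f-f_L\geq(z\cdot\nu)^2/(C|z|_\mu^2\,h)$. For \eqref{pair3}, take $L=K\cap\{|y-b|_\mu\leq\Lambda\}$, for which $s\geq1-n/\Lambda^2$.
\end{proof}

\subsection{Construction of the process}\label{construction}
We construct random measures $\mu_t=q_t1_K\,dy$ and $\rho_t=p_t1_E\,dx$, starting from the uniform ones. Let $b_t$, $A_t$, $h_t(\nu)$, and $|\cdot|_t$ be the quantities associated with $\mu_t$, and let $\bar b_t$ and $\bar A_t$ be the barycenter and covariance of $\rho_t$. The evolution has two parts.

\medskip
\noindent\emph{Diffusion.} With one standard Brownian motion $B_t$ in $\Rn$,
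\begin{equation}\label{SDE}
dq_t(y)=q_t(y)\,A_t^{-1/2}(y-b_t)\cdot dB_t,\qquad dp_t(x)=p_t(x)\,A_t^{-1/2}(x-\bar b_t)\cdot dB_t .
\end{equation}
The first equation is Eldan's process \cite{Eldan}. By It\^o's formula, both equations multiply the density by the exponential of a quadratic polynomial. They thus reduce to a finite-dimensional system with smooth coefficients. The measure $\mu_t$ is admissible, with
\begin{equation}\label{precision}
-\nabla^2\log q_t=\int_0^tA_s^{-1}\,ds,\qquad db_t=A_t^{1/2}dB_t .
\end{equation}

\noindent\emph{Splitting.} For $\theta\in\Rn$, let $\rho^\theta=\phi_\theta\,\rho$, where $\phi_\theta(x)=e^{\theta\cdot x}/\int e^{\theta\cdot x'}d\rho(x')$. With a small universal constant $\e_0$, fixed in Lemma~\ref{dissipation}, set
\[
k(\rho,\mu)=\max\big\{\Ent(\rho^\theta|\rho):\ |A^{1/2}\theta|\leq\e_0\big\}.
\]
To \emph{split} $\rho$, choose a maximizer $\theta$ measurably, put $\eta=1/(2\max_{\overline E}\phi_\theta)$, and write
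\[
\rho=\eta\rho^\theta+(1-\eta)\rho',\qquad\rho'=\frac{1-\eta\phi_\theta}{1-\eta}\,\rho .
\]
With probability $\eta$, using fresh randomness, we replace $\rho$ by $\rho^\theta$ and say that the process is \emph{killed}. Otherwise we replace $\rho$ by $\rho'$. A splitting takes no time and does not change $\mu$. A \emph{cleaning} consists of splitting repeatedly, until the process is killed or $k\leq1/16$.

\medskip
We clean at time zero if $k>1/16$. Afterwards we follow \eqref{SDE}, and we clean whenever $k(\rho_t,\mu_t)$ reaches $1/8$. The state at time $t$ always means the state after any cleaning performed at that time.

As long as the process is not killed, the initial cleaning produces a deterministic sequence of measures. If this sequence is finite, \emph{we translate $E$ once and for all so that its last term has barycenter zero}. (If it is infinite, no translation is needed.) We define an absolutely continuous process $w_t$, which follows the difference of the barycenters, by
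\begin{equation}\label{feedback}
w_0=0,\qquad dw_t=9z_t\,dt,\qquad z_t=\bar b_t-b_t-w_t .
\end{equation}
Thus $z_0=0$ if the initial cleaning is completed.

Finally, fix large numbers $T$, $R$, and $N$. The process \emph{fails}, and is stopped in its current state, as soon as one of the following occurs:
\begin{itemize}
\item it is killed;
\item $|z_t|_t\geq1$, during the diffusion or at the end of a cleaning;
\item $\|A_t^{-1}\|$ reaches $R$, or the $N$th splitting has been performed.
\end{itemize}
Otherwise it is stopped at time $T$. Let $\sigma\leq T$ be the stopping time, and let $\Suc$ be the event that the process does not fail. The translation of $E$ does not depend on $T$, $R$, or $N$. Up to $\sigma$, the coefficients in \eqref{SDE} are bounded, and there are at most $N$ splittings, each with $\eta\geq\frac12\exp(-\e_0\sqrt R\operatorname{diam}E)$. Hence the stopped local martingales below are martingales. In particular, $p_t(x)$ and $q_t(y)$ are martingales for all $x\in\overline E$ and $y\in K$, also across each splitting.

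The purpose of cleaning is the following consequence of $k(\rho,\mu)\leq1/8$:
\begin{equation}\label{subexp}
\int e^{\theta\cdot(x-\bary\rho)}\,d\rho\leq16\qquad\text{whenever }|A^{1/2}\theta|\leq\e_0 .
\end{equation}
To see this, let $s$ be a median of $\theta\cdot x$ under $\rho$. Pinsker's inequality gives $\rho^\theta(\theta\cdot x\leq s)\geq1/4$, so $\int e^{\theta\cdot x-s}d\rho\leq4$. Likewise $\int e^{s-\theta\cdot x}d\rho\leq4$, and then $e^{s-\theta\cdot\bary\rho}\leq4$ by Jensen's inequality. This proves \eqref{subexp}. In particular, $\bar A_t\leq CA_t$ for $t<\sigma$.

\subsection{Dissipation of the deficit}
Write $\Delta_t=\Delta(\rho_t,\mu_t)$, and let $\eta_j$ and $k_j>1/16$ be the values of $\eta$ and $k$ at the $j$th splitting. Let $\mathcal W_t^2$ be the minimum of $\int|(x-\bar b_t)-(y-b_t)|_t^2\,d\pi$ over the couplings $\pi$ of $\rho_t$ and $\mu_t$.

\begin{lemma}\label{dissipation}
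If $\e_0$ is a sufficiently small universal constant, then
\begin{equation}\label{dissipationineq}
\EE\Delta_\sigma+\frac12\,\EE\int_0^\sigma\mathcal W_t^2\,dt+\frac12\,\EE\sum_j\eta_jk_j\leq D .
\end{equation}
Moreover, $\EE\Delta_{t\wedge\sigma}\leq D$ for every $t\leq T$.
\end{lemma}

\begin{proof}
Given the stopped process, draw $(X,Y)$ from a measurably chosen maximizer in \eqref{pairdeficit} for $(\rho_\sigma,\mu_\sigma)$. Conditionally on the history up to any earlier stage, the law of $(X,Y)$ is a coupling of the two measures present at that stage, by the martingale property. The boundary term in \eqref{pairdeficit} is a martingale, and $\nabla\log p$ vanishes at the start. So $\EE\Delta_\sigma-D$ is the expected total change of
\begin{equation}\label{tracked}
-Y\cdot\nabla\log p_t(X)+\Ent(\rho_t)-\Ent(\mu_t).
\end{equation}

\noindent\emph{Step 1: The diffusion.} By \eqref{SDE},
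\[
-d\nabla\log p_t(x)=A_t^{-1}(x-\bar b_t)\,dt-A_t^{-1/2}dB_t .
\]
Since $Y$ has conditional mean $b_\sigma=\int_0^\sigma A_t^{1/2}dB_t$, we have $\EE[Y\cdot\int_0^\sigma A_t^{-1/2}dB_t]=n\,\EE\sigma$. The drifts of $\Ent(\rho_t)$ and $\Ent(\mu_t)$ are $-\frac12\int|x-\bar b_t|_t^2\,d\rho_t$ and $-n/2$. Using $\int|y-b_t|_t^2\,d\mu_t=n$, we find that the diffusion contributes
\begin{multline*}
\EE\int_0^\sigma\Big(A_t^{-1}[Y-b_t,X-\bar b_t]-\frac12|X-\bar b_t|_t^2-\frac n2\Big)dt\\
=-\frac12\,\EE\int_0^\sigma|(X-\bar b_t)-(Y-b_t)|_t^2\,dt\leq-\frac12\,\EE\int_0^\sigma\mathcal W_t^2\,dt .
\end{multline*}

\noindent\emph{Step 2: A splitting.} Condition on the history before a splitting of $(\rho,\mu)$. The expected change of $\Ent(\rho)$ is
\[
-\eta\,\Ent(\rho^\theta|\rho)-(1-\eta)\Ent(\rho'|\rho)\leq-\eta k .
\]
If the process is killed, $-\nabla\log p$ changes by $-\theta$, and $Y$ has mean $b$. Otherwise $-\nabla\log p$ changes by $\eta\phi_\theta\,\theta/(1-\eta\phi_\theta)$, and the law of $(X,Y)$ is some coupling $\pi'$ of $\rho'$ and $\mu$. So the expected change of the first term in \eqref{tracked} is
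\[
\eta\int\theta\cdot(y-b)\,d\pi'',\qquad\text{where}\quad\pi''=\frac{(1-\eta)\phi_\theta(x)}{1-\eta\phi_\theta(x)}\,\pi' .
\]
Here $\pi''$ is a probability measure with first marginal $\rho^\theta$, and $\Ent(\pi''|\pi')\leq k+\log2$. The second marginal of $\pi'$ is $\mu$, so the entropy inequality and \eqref{oneD} give
\[
\int\theta\cdot(y-b)\,d\pi''\leq C\e_0(k+2\log2).
\]
As $k>1/16$, this is at most $k/2$ for small $\e_0$. The splitting thus contributes at most $-\eta k/2$.

This proves \eqref{dissipationineq}. The last assertion is the same estimate with $t$ in place of $T$.
\end{proof}

\begin{lemma}\label{tracking}
Given $T$, the numbers $R$ and $N$ can be chosen so that
\[
\PR(\Suc^c)+\EE\int_0^\sigma|z_t|_t^2\,dt\leq CD .
\]
\end{lemma}

\begin{proof}
Let $H_k$ be the matrices in \eqref{third} for $\xi=A_t^{-1/2}(y-b_t)$, with $y$ distributed according to $\mu_t$. From \eqref{SDE} we get $dA_t=A_t^{1/2}(\sum_kH_k\,dB^k_t)A_t^{1/2}-A_t\,dt$, and hence
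\begin{equation}\label{inverse}
dA_t^{-1}=A_t^{-1/2}\Big(-\sum_kH_k\,dB_t^k+\Big(\Id+\sum_kH_k^2\Big)dt\Big)A_t^{-1/2}.
\end{equation}
By \eqref{third}, $e^{-9t}\tr A_t^{-1}$ is a supermartingale. So for large $R$, the probability that $\|A_t^{-1}\|$ reaches $R$ before time $T$ is at most $D$. For this $R$ the numbers $\eta_j$ are bounded below, so for large $N$ the probability of an $N$th splitting is at most $D$. The probability of being killed is $\EE\sum_j\eta_j\leq32D$. It remains to estimate $z_t$.

\medskip
\noindent\emph{Step 1: The diffusion.} Let $M_t=A_t^{-1/2}\bar A_tA_t^{-1/2}-\Id$ and $\zeta=A_t^{-1/2}z_t$. Then
\[
dz_t=A_t^{1/2}M_t\,dB_t-9z_t\,dt .
\]
By \eqref{inverse} and \eqref{third}, the drift of $|z_t|_t^2$ is
\[
|M_t|^2-17|\zeta|^2+\sum_k|H_k\zeta|^2-2\sum_kM_te_k\cdot H_k\zeta\leq2|M_t|^2-|\zeta|^2 .
\]
Let $\bar\xi=A_t^{-1/2}(x-\bar b_t)$, and couple $\bar\xi$ and $\xi$ as in the definition of $\mathcal W_t$. Then
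\[
M_t=\int(\bar\xi-\xi)\otimes\bar\xi+\xi\otimes(\bar\xi-\xi)\,d\pi .
\]
Both $\xi$ and $\bar\xi$ have covariance at most $C\,\Id$, so $|M_t|\leq C\mathcal W_t$ by the Cauchy--Schwarz inequality.

\medskip
\noindent\emph{Step 2: A cleaning at a positive time.} Condition on the history before such a cleaning. Its initial measure $\rho$ satisfies \eqref{subexp}. If the process is not killed, the cleaning produces a determined sequence $\rho_{(1)}=\rho,\dots,\rho_{(J+1)}$. Index its splittings by $1\leq j\leq J$, and let $m_j$ be the probability of reaching $\rho_{(j)}$. Then $m_j\eta_j=m_j-m_{j+1}$, $m_j\rho_{(j)}\leq\rho$, and
\[
\rho=\sum_{j\leq J}m_j\eta_j\,\rho_{(j)}^{\theta_j}+m_{J+1}\rho_{(J+1)} .
\]
In particular $\Ent(\rho_{(j)}^{\theta_j}|\rho)\leq k_j+\log(1/m_j)$. The entropy inequality and \eqref{subexp} now give
\[
m_{J+1}\big|\bary\rho_{(J+1)}-\bary\rho\big|_t\leq C\sum_{j\leq J}m_j\eta_j\Big(1+k_j+\log\frac1{m_j}\Big)\leq C\sum_{j\leq J}m_j\eta_jk_j .
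\]
In the last step we used $k_j>1/16$ and
\[
\sum_{j\leq J}m_j\eta_j\log\frac1{m_j}\leq\int_{m_{J+1}}^1\log\frac1s\,ds\leq1-m_{J+1}=\sum_{j\leq J}m_j\eta_j .
\]

\noindent\emph{Step 3: Conclusion.} Let $\Psi_t=\min\{|z_t|_t^2,1\}$, and set $\Psi=0$ if the process is killed or performs its $N$th splitting. Then $\Psi_0=0$. A later cleaning increases $\Psi$ by at most twice the displacement of the barycenter in the norm $|\cdot|_t$. Steps 1 and 2 and Lemma~\ref{dissipation} give
\[
\EE\Psi_\sigma+\EE\int_0^\sigma|z_t|_t^2\,dt\leq C\,\EE\int_0^\sigma\mathcal W_t^2\,dt+C\,\EE\sum_j\eta_jk_j\leq CD .
\]
The remaining kind of failure has probability at most $\EE\Psi_\sigma$.
\end{proof}

From now on, $R$ and $N$ are chosen as in Lemma~\ref{tracking}.

\subsection{The process seen from a point}
For $x\in\overline E$, let $\PR^x$ be the probability measure with density $p_\sigma(x)$ with respect to $\PR$. Then $\int_E\PR^x\,dx=\PR$. Fix also a vector $a$ with $f(a)=1$, and consider the continuous processes
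\[
u_t=a\cdot(x-w_t)-1,\qquad h_t=h_t(a)=1-a\cdot b_t,\qquad v_t=|A_t^{1/2}a| .
\]
By Girsanov's theorem, $B_t$ has drift $A_t^{-1/2}(x-\bar b_t)$ under $\PR^x$. So there is a real $\PR^x$-Brownian motion $\widetilde B_t$ such that, for $t<\sigma$,
\begin{equation}\label{scalar}
du_t=-9\,a\cdot z_t\,dt,\qquad dh_t=-(u_t+h_t-a\cdot z_t)\,dt+v_t\,d\widetilde B_t,\qquad|a\cdot z_t|\leq v_t\leq h_t .
\end{equation}
The inequalities follow from $|z_t|_t<1$ and \eqref{dikin}.

\begin{lemma}\label{decay}
For every $r>0$,
\begin{equation}\label{occupation}
\int_0^\sigma v_t^2\,1_{\{v_t\leq r\}}\,dt\leq2r^2 .
\end{equation}
Moreover, with $\omega=1+|u_0|$, the following holds with $\PR^x$-probability at least $9/10$:
\begin{equation}\label{good}
v_t\leq C\omega e^{-t/2}\quad\text{and}\quad|u_t+h_t|\leq C\omega e^{-t/4}\qquad\text{for all }t\leq\sigma .
\end{equation}
\end{lemma}

\begin{proof}
We have $v_t^{-2}=\min\{A_t^{-1}[y,y]:a\cdot y=1\}$. Thus \eqref{dikin} and \eqref{precision} give $v_t^{-2}\geq\int_0^tv_s^{-2}ds$, and by Gronwall's lemma,
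\begin{equation}\label{gronwall}
v_t^{-2}\geq e^{t-t_0}\int_0^{t_0}v_s^{-2}\,ds\qquad\text{for }t_0\leq t\leq\sigma .
\end{equation}
The first unit of time spent in $\{v\leq r\}$ contributes at most $r^2$ to \eqref{occupation}. If it is completed at time $t_0$, then $v_t^2\leq r^2e^{t_0-t}$ afterwards. This proves \eqref{occupation}.

The coefficients in \eqref{scalar} are bounded by $C(|u_t|+h_t)$, and $h_0=1$. The inequalities of Doob and Gronwall give $\EE^x\sup_{t\leq1\wedge\sigma}h_t^2\leq C\omega^2$. Using $v_t\leq h_t$ and \eqref{gronwall} with $t_0=1$, we find that $v^*=\sup_{t\leq\sigma}e^{t/2}v_t$ satisfies $\EE^x(v^*)^2\leq C\omega^2$. Next, by \eqref{scalar},
\[
e^t(u_t+h_t)=u_0+1-8\int_0^te^s\,a\cdot z_s\,ds+\int_0^te^sv_s\,d\widetilde B_s .
\]
The first integral is at most $2v^*e^{t/2}$ in absolute value, and the second has quadratic variation at most $(v^*)^2e^t$. By Doob's inequality, the supremum of $(u_t+h_t)^2$ over $[j,j+1]\cap[0,\sigma]$ has expectation at most $C\omega^2e^{-j}$. Summing over integers $j\geq0$ gives $\EE^x\sup_{t\leq\sigma}e^{t/2}(u_t+h_t)^2\leq C\omega^2$. Now \eqref{good} follows from Markov's inequality.
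\end{proof}

\section{Stability for an arbitrary surface tension}\label{stability}

In the next two propositions, $\bary K=0$ and $E$ is translated as in Section~\ref{construction}. We first estimate the part of $E$ that lies outside $K$.

\begin{proposition}\label{outer}
We have
\[
|E\setminus K|\leq C\sqrt{nD},\qquad\int_{E\setminus K}\Big(1-\frac1{f_*}\Big)dx\leq CD\log n .
\]
\end{proposition}

\begin{proof}
Given the stopped process, draw $Y$ from $\mu_\sigma$. We do this under $\PR$ and under each $\PR^x$. Let $Q_{t,z}$ and $G_t$ be the functions \eqref{QG} for $\mu_t$, let $\lambda_t=144\,e^{t/8}$, and set
\[
Z_1=\int_0^\sigma e^{-t/8}\,Q_{t,z_t}(Y)^{1/2}\,dt,\qquad Z_2=\int_0^\sigma e^{-3t/8}\,G_t(Y+\lambda_tz_t)\,dt .
\]

\noindent\emph{Step 1: The size of $Z_1$ and $Z_2$.} Under $\PR$, the law of $Y$ given the history up to a time $t<\sigma$ is $\mu_t$. Lemmas~\ref{shift} and~\ref{tracking} therefore give
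\begin{equation}\label{Z2}
\EE Z_2\leq C\log n\;\EE\int_0^\sigma e^{-t/8}|z_t|_t^2\,dt\leq CD\log n .
\end{equation}
Lemma~\ref{shift} also gives $\int(Q_{t,z_t}^{1/2}-r)_+\,d\mu_t\leq C|z_t|_t^2/r$ for $r>0$. Hence $\EE(Z_1-8r)_+\leq CD/r$, and by Markov's inequality,
\begin{equation}\label{Z1}
\PR(Z_1^2>s)\leq CD/s\qquad\text{for all }s>0 .
\end{equation}

\noindent\emph{Step 2: A pointwise bound.} Let $E_0=\{x\in E:\PR^x(\Suc^c)\leq1/4\}$. Then $|E\setminus E_0|\leq4\PR(\Suc^c)\leq CD$. We claim that for $x\in E_0\setminus K$, with $\PR^x$-probability at least $1/2$,
\begin{equation}\label{pointwise}
1-\frac1{f_*(x)}\leq C\min\{Z_1^2,Z_2\}+Ce^{-T/4}.
\end{equation}
Choose $a$ with $f(a)=1$ and $a\cdot x=f_*(x)$. Then $\omega=f_*(x)$, and the left side of \eqref{pointwise} is $u_0/\omega$. With $\PR^x$-probability at least $1/2$, the event $\Suc$ occurs, \eqref{good} holds, and $|a\cdot(Y-b_T)|\leq10v_T$. We work on this event.

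Put $\ell=1-a\cdot Y>0$. Then $|\ell-h_T|\leq10v_T$, so $|u_T+\ell|\leq C\omega e^{-T/4}$. Also $|u_t-u_T|\leq9\int_t^Tv_s\,ds\leq C\omega e^{-t/2}$. Consequently
\[
h_t\leq\ell+C\omega e^{-t/4},\qquad u_0+\ell\leq9\int_0^T(a\cdot z_t)_+\,dt+C\omega e^{-T/4}.
\]
Let $I=\{t\leq T:\ell\leq C_0\omega e^{-t/4}\}$. For $t\notin I$ we have $|a\cdot z_t|\leq v_t\leq(C/C_0)\,\ell e^{-t/4}$. For a large universal $C_0$, these times contribute at most $\ell/2$ to the right side above. Thus
\begin{equation}\label{key}
u_0+\frac\ell2\leq9\int_I(a\cdot z_t)_+\,dt+C\omega e^{-T/4},\qquad h_t\leq C\omega e^{-t/4}\quad\text{for }t\in I .
\end{equation}
Testing the two suprema in \eqref{QG} with $\nu=a$, we get
\[
(a\cdot z_t)_+\leq\big(\ell\,h_t\,Q_{t,z_t}(Y)\big)^{1/2},\qquad(a\cdot z_t)_+\leq\frac{\ell+h_t\,G_t(Y+\lambda_tz_t)}{\lambda_t}.
\]
By the first bound, the integral term in \eqref{key} is at most $C\sqrt{\omega\ell}\,Z_1\leq\ell/2+C\omega Z_1^2$. By the second, it is at most $\ell/2+C\omega Z_2$. This proves \eqref{pointwise}.

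\medskip
\noindent\emph{Step 3: Conclusion.} The variables $Z_1$ and $Z_2$ do not depend on $x$, and $\int_E\PR^x\,dx=\PR$. We integrate \eqref{pointwise} over $E_0\setminus K$, use \eqref{Z2} and $|E\setminus E_0|\leq CD$, and let $T\to\infty$. This gives the second estimate of the proposition. In the same way, \eqref{Z1} gives
\[
\big|\{x\in E:\ 1-1/f_*(x)>s\}\big|\leq CD/s\qquad\text{for }0<s<1 .
\]
Hence $|E\setminus K|\leq(1-s)^{-n}-1+CD/s$. If $D\leq1/(4n)$, the choice $s=\sqrt{D/n}$ gives the first estimate. For larger $D$ that estimate is trivial.
\end{proof}

For the part of $K$ that $E$ misses, we look at the process from points of $\pa E$.

\begin{proposition}\label{inner}
We have
\[
\int_{K\setminus E}(1-f_*)\,dx\leq C\kp D .
\]
\end{proposition}

\begin{proof}
For $x\in\pa E\cap K$, take $a=\nu_E(x)/f(\nu_E(x))$ and set
\[
\gamma=\gamma(x)=1-a\cdot x=-u_0,\qquad\text{so that}\quad0<\gamma\leq1+\kp,\quad\omega=1+\gamma .
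\]
In Steps 1--3 we prove that
\begin{equation}\label{boundarygoal}
\int_{\pa E\cap K}\min\Big\{\gamma^2,\frac\gamma n,\frac1n\Big\}f(\nu)\leq CD .
\end{equation}
Fix $\Lambda\geq\sqrt{2n}$, independent of $T$, with $\Ent_2(n/\Lambda^2)\leq D$. Define
\[
Z_3=\int_0^\sigma e^{-t/8}\,\frac{(a\cdot z_t)^2}{h_t}\,dt,\qquad Z_4=h_\sigma1_{\Suc^c}+(h_T-\Lambda v_T)_+1_{\Suc}.
\]
Let $\sigma'$ be the first time at which $|u_t-u_0|=\gamma/2$, and let $\sigma'=\sigma$ if there is no such time.

\medskip
\noindent\emph{Step 1: With $\PR^x$-probability at least $9/10$, we have $h_{\sigma'}\geq c\min\{\gamma,1\}$.} Put $r=\min\{\gamma,1\}/2$ and $y_t=r/h_t$. For $t<\sigma'$ we have $-u_t\geq r$, so the drift of $h_t$ is at least $r-2h_t$ by \eqref{scalar}. Where $y_t>6$, It\^o's formula and $v_t\leq h_t$ show that the drift of $(y_t-6)_+^2$ is at most
\[
-2y_t(y_t-6)(y_t-2)+\frac{v_t^2}{h_t^2}\big(y_t^2+2y_t(y_t-6)\big)\leq y_t^2\Big(\frac{v_t^2}{h_t^2}-(y_t-6)\Big).
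\]
This is nonpositive for $y_t\geq7$. For $6<y_t<7$ it is at most $7^4v_t^2/r^2$, and there $v_t\leq r$. Since $y_0<6$, \eqref{occupation} gives $\EE^x(y_{\sigma'}-6)_+^2\leq2\cdot7^4$, and the claim follows.

\medskip
\noindent\emph{Step 2: A pointwise bound.} With $\PR^x$-probability at least $4/5$, both \eqref{good} and the conclusion of Step 1 hold. On this event there are two cases.

Suppose first that $|u_{\sigma'}-u_0|=\gamma/2$, so that $9\int_0^{\sigma'}|a\cdot z_t|\,dt\geq\gamma/2$. Define $t_1>0$ by $\gamma=C_0\omega e^{-t_1/2}$. For a large universal $C_0$, \eqref{good} shows that the times after $t_1$ contribute at most $\gamma/4$. For $t\leq t_1\wedge\sigma'$ we have $h_t\leq|u_t+h_t|+2\gamma\leq C\omega e^{-t/4}$. By the Cauchy--Schwarz inequality,
\[
\gamma^2\leq CZ_3\int_0^{t_1\wedge\sigma'}e^{t/8}h_t\,dt\leq C(1+\gamma)Z_3 .
\]
In the other case $\sigma'=\sigma$, and Step 1 gives $c\min\{\gamma,1\}\leq h_\sigma\leq Z_4+C\Lambda\omega e^{-T/2}$. Combining the two cases and taking expectations,
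\begin{equation}\label{pointwise2}
\min\Big\{\gamma^2,\frac\gamma n,\frac1n\Big\}\leq C\,\EE^x\Big[Z_3+\frac{Z_4}{n}\Big]+C\Lambda\kp e^{-T/2}.
\end{equation}

\noindent\emph{Step 3: Integration over the boundary.} Recall that $p_t(x)$ is the density process of $\PR^x$, and that $|z_t|_t<1$ for $t<\sigma$. By \eqref{pair2} and Lemmas~\ref{dissipation} and~\ref{tracking},
\begin{align*}
\int_{\pa E\cap K}\EE^x[Z_3]\,f(\nu)&\leq\EE\int_0^\sigma e^{-t/8}\Big(\int_{\pa E}\frac{(z_t\cdot\nu)^2}{h_t(\nu)}\,p_t\Big)dt\\
&\leq C\,\EE\int_0^\sigma e^{-t/8}\big(|z_t|_t^2+\Delta_t\big)\,dt\leq CD .
\end{align*}
Similarly, using \eqref{pair1} on $\Suc^c$ and \eqref{pair3} on $\Suc$,
\[
\int_{\pa E\cap K}\EE^x[Z_4]\,f(\nu)\leq Cn\big(\PR(\Suc^c)+\EE\Delta_\sigma\big)+2\,\EE\Delta_\sigma+2D\leq CnD .
\]
Integrating \eqref{pointwise2} and letting $T\to\infty$, we obtain \eqref{boundarygoal}.

\medskip
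\noindent\emph{Step 4: From the boundary to the volume.} Since $\int_K(1-f_*)\,dx=1/(n+1)$, we may assume that $D\leq c/n$ with $c$ small. Then $|K\setminus E|=|E\setminus K|\leq1/4$ by Proposition~\ref{outer}. Put $r_1=1-1/(2n)$. For $r_1\leq r\leq1$ we have $m(r)/r^n\leq1/2$, so \eqref{intersection} gives
\[
m(r)\leq2\int_{\pa E\cap K}\big(\gamma-(1-r)\big)_+f(\nu)
\]
for almost every such $r$. We integrate in $r$ and use $\gamma\leq2\kp$ and \eqref{boundarygoal}:
\[
\int_{r_1}^1m(r)\,dr\leq\int_{\pa E\cap K}\min\Big\{\gamma^2,\frac\gamma n\Big\}f(\nu)\leq C\kp D .
\]
As $m$ is nondecreasing, it follows that $m(r_1)\leq Cn\kp D$. Finally, integrating \eqref{union} gives
\[
\int_0^{r_1}m(r)\,dr\leq\frac{2\,(D+m(r_1))}{n-1}\leq C\kp D .\qedhere
\]
\end{proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{osc}]
We make the reductions of Section~\ref{reduction}. Suppose first that $\bary K=0$, so that $\kp\leq n$. Inserting Propositions~\ref{outer} and~\ref{inner} and \eqref{singular} into \eqref{betaformula}, we get $\bp(E)^2\leq C(\kp+\log n)D$. This is \eqref{osccentered}.

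In general, let $b=\bary K$ and let $\tilde f_*$ be the gauge function of $K-b$. Every $a$ with $f(a)=1$ satisfies $0<1-a\cdot b\leq2\kp$, and
\[
f_*(x)-1=\max_{f(a)=1}(a\cdot x-1),\qquad\tilde f_*(x-b)-1=\max_{f(a)=1}\frac{a\cdot x-1}{1-a\cdot b}.
\]
Hence $|f_*(x)-1|\leq2\kp|\tilde f_*(x-b)-1|$ for all $x$. Also, $1-1/s$ lies between $\frac12\min\{s-1,1\}$ and $\min\{s-1,1\}$ for $s\geq1$. The deficit of $E$ is the same for $K$ and for $K-b$. Applying the two propositions to $K-b$, we therefore find that a translate of $E$ satisfies
\[
\int_{E\setminus K}\Big(1-\frac1{f_*}\Big)dx\leq C\kp D\log n,\qquad\int_{K\setminus E}(1-f_*)\,dx\leq C\kp nD .
\]
Now \eqref{singular} and \eqref{betaformula} give $\bp(E)^2\leq C\kp(n+\kp)D$, which implies \eqref{oscgeneral}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Translating $K$ changes neither $\ap$ nor $\dep$, so we may assume that $\bary K=0$. Proposition~\ref{outer} gives $\ap(E)^2\leq4|E\setminus K|^2\leq CnD=Cn^2\dep(E)$, which is \eqref{mainalpha}. Adding \eqref{osccentered} and using $\kp\leq n$ gives \eqref{mainboth}.
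\end{proof}

\section{Sharpness of the estimates}\label{examples}

The first example is the familiar one behind the conjectured order $n^2$; compare \cite{Segal,Har}.

\begin{example}\label{boxes}
Let $K=(-1,1)^n$ and $k=\lfloor n/2\rfloor$. Let $E_t$ be obtained from $K$ by multiplying $k$ coordinates by $e^t$ and $k$ others by $e^{-t}$, where $t>0$. Then $|E_t|=|K|$ and
\[
\dep(E_t)=\frac{2k}{n}(\cosh t-1),\qquad\ap(E_t)=2(1-e^{-kt}).
\]
So $\ap(E_t)^2/\dep(E_t)\to4kn\geq n^2$ as $t\to0$. For any $E$, comparing with annuli in \eqref{betaformula}, as in \cite[Section 2.3]{Neu}, gives
\[
\bp(E)^2\geq2-\Big(1-\frac{\ap(E)}2\Big)^{1/n'}-\Big(1+\frac{\ap(E)}2\Big)^{1/n'}\geq\frac{n-1}{4n^2}\,\ap(E)^2 .
\]
Hence $\liminf_{t\to0}\bp(E_t)^2/\dep(E_t)\geq(n-1)/4$. The exponents in Theorems~\ref{main} and~\ref{osc} and the order $n^2$ in Theorem~\ref{main} are therefore optimal, and the constant in \eqref{osccentered} must be at least of order $n$.
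\end{example}

The second example shows that $\bp$ is sensitive to the position of the origin.

\begin{example}\label{pyramid}
In $\mathbb R^3$, for small $t>0$, let
\[
K_0=\{\max\{|x_1|,|x_2|\}<x_3<1\},\qquad F_t=\{|x_1|<x_3+t,\ |x_2|<x_3-t,\ x_3<1\}.
\]
Take the Wulff shape $K=K_0-\e e_3$ with $\e>0$ small, so that $\kp$ is of order $1/\e$. The energy can be computed with the support function of $K_0$, which vanishes on the lateral normals of $F_t$. Thus $\Phi(F_t)=4(1-t^2)$. Since $|F_t|=\frac43(1-3t^2+2t^3)$, we get $\dep(F_t)=t^2+O(t^3)$. Let $E_t$ be the dilate of $F_t$ with volume $|K|$.

We have
\[
f_*(x-\e e_3)=\max\Big\{\frac{x_3-\e}{1-\e},\ 1+\frac{\max\{|x_1|,|x_2|\}-x_3}{\e}\Big\}.
\]
In the slab $\{1/4<x_3<1/2\}$, it follows that $|1-1/f_*(x-\e e_3)|\geq1/2$ outside a set of volume $C\e$. The horizontal sections of $K_0$ in this slab are squares of side between $1/2$ and $1$. Those of any translate of $E_t$ are empty, or are rectangles whose sides differ by at least $4t$. So the symmetric difference of the two sections has area at least $t/2$. Choosing $\e=ct$ with $c$ small and using \eqref{betaformula}, we obtain $\bp(E_t)^2\geq ct$. Therefore
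\[
\bp(E_t)^2\geq c\,\kp\,\dep(E_t)\qquad\text{and}\qquad\bp(E_t)^4\geq c\,\dep(E_t),
\]
while $\dep(E_t)\to0$. For $n>3$, take the products of $K$ and $E_t$ with $(-1,1)^{n-3}$. The same argument, applied where the last $n-3$ coordinates are at most $1/2$ in absolute value, gives these inequalities with constants depending on $n$.
\end{example}

\end{document}
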